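# Edge subdivisions suffice: common refinements without inverse moves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ludwig and Reitzner proved that any two dissections of a polyhedron into simplices are connected by bisections of simplices and their inverses. We prove that, in every dimension, the two dissections have a common refinement obtained by bisections alone. We also prove that any two triangulations of a polyhedron have a common subdivision obtained by subdividing edges only. This strengthens the theorem of Adiprasito and Pak on common stellar subdivisions and proves a conjecture of Lutz and Nevo. Both results follow from one theorem: every piecewise linear map becomes simplicial after edge subdivisions of its source and target. The proof is self-contained.

## 1. Introduction

An *$n$-polyhedron* $P\subset\mathbb R^N$ is a finite union of $n$-dimensional polytopes. A *dissection* of $P$ is a finite set of $n$-simplices with union $P$, no two of which meet in a set of dimension $n$. (These are called triangulations in [LR].) We reserve the word *triangulation* for a geometric simplicial complex. Complexes are finite unless stated otherwise.

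A *bisection* cuts one simplex of a dissection into two simplices, by a hyperplane through an $(n-2)$-face and an interior point of the opposite edge. The *elementary moves* of [LR] are bisections and their inverses.

An *edge subdivision* of a simplicial complex is a stellar subdivision at an interior point of an edge. It bisects all simplices containing that edge. We write $K\rightsquigarrow K'$ if $K'$ is obtained from $K$ by finitely many edge subdivisions.

### Previous results

The following results allow inverse moves.

- Alexander [Al] and Newman [Ne] showed that piecewise linearly (PL) homeomorphic complexes are connected, up to isomorphism, by edge subdivisions and their inverses.
- Morelli [Mo] and Włodarczyk [Wl] proved geometric versions for stellar subdivisions and their inverses.
- Ludwig and Reitzner [LR, Theorem 1] showed that any two dissections of a polyhedron are connected by elementary moves.

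Without inverse moves, the best result known in all dimensions is due to Adiprasito and Pak [AP]. They showed that any two triangulations of a polyhedron have a common iterated *stellar* subdivision, where faces of any dimension may be subdivided. Iannella and Weinstein [IW] extended this to locally finite complexes. For unimodular fans of dimension three, Tschinkel and Zhang [TZ] recently proved Oda's conjecture, in which all subdivisions must remain unimodular.

These results leave two problems open.

1. *Do any two dissections have a common refinement by bisections alone?* Sah asserted this in [Sa, Lemma 2.2]. Ludwig and Reitzner point out that the assertion is an open problem, and their theorem serves as a weaker substitute.
2. *Do PL homeomorphic complexes have a common refinement by edge subdivisions alone?* This is a conjecture of Lutz and Nevo [LN, Conjecture 1.4]. They proved it when the two complexes differ by one stellar subdivision.

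A stellar subdivision need not be a sequence of bisections. For example, starring a triangle at an interior point adds no boundary vertex, whereas the first bisection always does.

### New results

We answer both questions affirmatively.

**Theorem A.** *Let $\alpha_1,\dots,\alpha_r$ be dissections of an $n$-polyhedron $P$. There is a triangulation $M$ of $P$ such that every $\alpha_i$ can be transformed into the set of $n$-simplices of $M$ by bisections alone.*

**Theorem B.** *If $K$ and $L$ are simplicial complexes with $|K|=|L|$, there is a complex $M$ with $K\rightsquigarrow M$ and $L\rightsquigarrow M$. Any two PL homeomorphic complexes have isomorphic iterated edge subdivisions.*

Both follow from our main theorem.

**Theorem C.** *Let $K,L$ be simplicial complexes and let $f:|K|\to|L|$ be a PL map. There are $K\rightsquigarrow K'$ and $L\rightsquigarrow L'$ such that $f:K'\to L'$ is simplicial.*

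With arbitrary subdivisions in place of edge subdivisions, Theorem C is classical [RS, Chapter 2]. Our proof works over any ordered field, so rational data give rational subdivision points. Theorem D in Section 6 extends Theorem C to proper maps of locally finite complexes, which strengthens [IW].

### Method

From [AP] we take the idea of aligning a triangulation with the projection from a point and then sweeping it towards that point (their "scaling" and "shedding"). We use none of their results.

The new ingredient is an induction over *all maps*, on the dimension of the *target*. Aligning a triangulation with a projection is then an instance of the theorem itself, with a target of smaller dimension. Once the target is aligned, the map can be made simplicial around one more vertex of the source.

## 2. Fans and three elementary lemmas

We work with cones, so that projection from a point becomes a linear map. All vector spaces are finite-dimensional over a fixed ordered field $\mathbb F$. The reader may take $\mathbb F=\mathbb R$.

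Write $\langle\,\cdots\rangle$ for the set of nonnegative linear combinations. A *polyhedral cone* is a set defined by finitely many weak homogeneous linear inequalities, or equivalently a finitely generated cone. A cone is *simplicial* if it has linearly independent generators; this includes $\{0\}$.

A *fan* $K$ is a finite nonempty set of simplicial cones, closed under taking faces, in which any two cones meet in a common face. Its support $|K|$ is the disjoint union of the relative interiors of its cones. In particular, if the relative interior of $\rho\in K$ meets $\sigma\in K$, then $\rho$ is a face of $\sigma$. The dimension of $K$ is the largest dimension of its cones.

A *vertex* of $K$ is a generator of a one-dimensional cone, and positive multiples count as the same vertex. An *edge* is a two-dimensional cone.

Let $x$ lie in the relative interior of an edge $\langle a,b\rangle$. The edge subdivision at $x$ replaces each cone $\langle a,b,\tau\rangle$, where $\tau$ is the face opposite the edge, by
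$$\langle a,x,\tau\rangle,\qquad \langle x,b,\tau\rangle,\qquad \langle x,\tau\rangle .$$
Every new edge contains $x$. We use the notation $\rightsquigarrow$ for fans too. The following is immediate from the definition.

**(F1)** Let $A$ be a subfan of $K$. If $K\rightsquigarrow K'$, the cones of $K'$ contained in $|A|$ form a fan $K'|_A$. It is obtained from $A$ by performing those subdivisions whose points lie in $|A|$. Conversely, any sequence $A\rightsquigarrow A'$ can be performed in $K$, giving $K\rightsquigarrow K'$ with $K'|_A=A'$.

A map $f:|K|\to|L|$ is called

- *PL* if $|K|$ is a finite union of polyhedral cones on each of which $f$ is linear;
- *compatible with $(K,L)$* if it maps each cone of $K$ linearly **into** a cone of $L$;
- *simplicial* if it maps each cone of $K$ linearly **onto** a cone of $L$.

Vertices may be mapped to $0$. Compatibility persists when $K$ is subdivided. Since any set of vertices of a simplicial cone spans a face, we have the following criterion.

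**(F2)** A map that is linear on each cone of $K$ is simplicial if and only if, for each $\sigma\in K$, the nonzero images of the vertices of $\sigma$ are vertices of a single cone of $L$.

We shall prove the following form of Theorem C.

**Theorem C′.** *Let $K,L$ be fans and let $f:|K|\to|L|$ be PL. There are $K\rightsquigarrow K'$ and $L\rightsquigarrow L'$ such that $f:K'\to L'$ is simplicial.*

The next three lemmas are standard in spirit. We prove them in the form needed.

**Lemma 1 (cutting).**

(a) *Given a fan $K$ and polyhedral cones $P_1,\dots,P_k$, there is $K\rightsquigarrow K'$ such that each cone of $K'$ whose relative interior meets $P_j$ is contained in $P_j$.*

(b) *If $f:|K|\to|L|$ is PL, there is $K\rightsquigarrow K'$ such that $f$ is compatible with $(K',L)$.*

(c) *Every nonempty finite union of polyhedral cones is the support of a fan.*

*Proof.* (a) Let $h$ be a linear functional. If an edge $\langle a,b\rangle$ has $h(a)>0>h(b)$, subdivide it at a point where $h=0$. This reduces the number of such edges by one. Eventually $h\ge0$ or $h\le0$ on each cone, and this persists under further subdivision.

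Do this for all the inequalities $h\ge0$ that define the $P_j$. If one of them holds at a relative interior point of a resulting cone, it holds on that whole cone. This proves (a).

(b) Apply (a) to the polyhedral cones $P\cap f^{-1}(\lambda)$, where $P$ runs through the pieces on which $f$ is linear and $\lambda\in L$.

(c) Apply (a) to the fan of all coordinate orthants and their faces, and keep the cones contained in the union. ∎

**Lemma 2 (lifting).** *If $f:K\to L$ is simplicial and $L\rightsquigarrow L'$, there is $K\rightsquigarrow K'$ such that $f:K'\to L'$ is simplicial. Each new vertex of $K'$ is mapped to a new vertex of $L'$.*

*Proof.* It suffices to treat one subdivision, of an edge $\langle a,b\rangle\in L$ at $c$. Each edge of $K$ that is mapped onto $\langle a,b\rangle$ is mapped isomorphically. Subdivide all these edges, in any order, at the preimages of $c$, and call the result $K'$.

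Every new edge has a vertex mapped to $c$. Hence no cone of $K'$ has both a vertex mapped to $a$ and a vertex mapped to $b$.

Let $\sigma'\in K'$ lie in $\sigma\in K$. The nonzero images of the vertices of $\sigma'$ are vertices of $f(\sigma)$ or equal to $c$, and $c$ occurs only if $\langle a,b\rangle\subset f(\sigma)$. They do not include both $a$ and $b$. So they are vertices of one cone of $L'$, and (F2) applies. ∎

**Lemma 3 (convexity).** *Let $S\rightsquigarrow M$. There is a function $\psi:|S|\to\mathbb F$, linear on each cone of $M$, with the following property. Whenever $\rho\in M$, $\lambda\in S$ and $\rho\subset\lambda$, some linear functional $\ell$ satisfies $\ell\le\psi$ on $\lambda$, with equality exactly on $\rho$.*

*Proof.* Since $\lambda$ is a union of cones of $M$, the condition says that $\psi-\ell$ vanishes at the vertices of $\rho$ and is positive at the other vertices of $M$ in $\lambda$. For $M=S$ we can take $\psi=0$, because $\lambda$ is simplicial.

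Suppose $\psi$ works for $M$, and let $M'$ arise by subdividing $\langle a,b\rangle$ at $x$. Rescale so that $x=a+b$. Let $\chi$ be linear on the cones of $M'$, equal to $1$ at $x$ and to $0$ at all other vertices. Put $\psi'=\psi-\varepsilon\chi$ with $\varepsilon>0$.

Let $\rho'\in M'$ lie in $\lambda\in S$. Let $\rho\subset\lambda$ be the smallest cone of $M$ containing $\rho'$, and let $\ell$ be a functional for $(\rho,\lambda)$. Choose a linear functional $m$ as follows.

- If $x$ is not a vertex of $\rho'$, then $\rho'=\rho$. Take $m=0$.
- Otherwise $\rho=\langle a,b,\tau\rangle$. Take $m=0$ on $\tau$. Take $(m(a),m(b))=(0,1)$, $(1,0)$ or $(\frac12,\frac12)$, according as $\rho'=\langle a,x,\tau\rangle$, $\langle x,b,\tau\rangle$ or $\langle x,\tau\rangle$.

Then $m-\chi$ vanishes at the vertices of $\rho'$ and is positive at the other vertices of $M'$ in $\rho$. Since $\psi=\ell$ on $\rho$, the same holds for
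$$\psi'-(\ell-\varepsilon m)=(\psi-\ell)+\varepsilon(m-\chi).$$
At the vertices of $M'$ in $\lambda\setminus\rho$ we have $\psi-\ell>0$, so the displayed function is positive there for small $\varepsilon$. There are only finitely many conditions, so one $\varepsilon$ satisfies them all. ∎

## 3. Radial fans

Let $L$ be a fan in a vector space $V$, and let $0\ne v\in|L|$. We do not assume that $v$ is a vertex. The *star* $\operatorname{St}_L(v)$ is the subfan consisting of the cones that contain $v$ and their faces. Each of its maximal cones contains $v$. Hence its support is closed under adding positive multiples of $v$, and does not contain $-v$.

Let $\pi:V\to V/\mathbb Fv$ be the quotient map. A fan $M$ in $V$ is *radial at $v$* if $\pi$ is a simplicial map from $M$ to some fan in $V/\mathbb Fv$. A vertex $y$ of $M$ is *far* if no cone of $M$ contains both $y$ and $v$.

The next lemma gives an order in which the far vertices can be moved towards $v$. Ordering cells by the slopes of a convex function is a familiar device; compare [Ed].

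**Lemma 4 (sweeping).** *Let $S=\operatorname{St}_L(v)$ and $S\rightsquigarrow M$, and suppose that $M$ is radial at $v$. Then $v$ is a vertex of $M$. Moreover, to each far vertex $y$ one can assign a number $s(y)\in\mathbb F$ and a vertex $y^+$ of $M$ in the relative interior of $\langle y,v\rangle$, so that the following hold for every $\rho\in M$.*

(a) *If $\rho$ has no far vertex, then $\rho$ and $v$ lie in a common cone of $M$.*

(b) *If $y$ minimizes $s$ among the far vertices of $\rho$, then $\rho$ and $y^+$ lie in a common cone of $M$.*

*Proof.* Let $\sigma\in M$ contain $v$ in its relative interior. Then $0=\pi(v)$ is a positive combination of the images of the vertices of $\sigma$. The simplicial cone $\pi(\sigma)$ contains no line, so all these images vanish. Thus $\sigma=\langle v\rangle$, and $v$ is a vertex.

For $p\in|M|$, the half-line $\{p+tv:t\ge0\}$ lies in $|M|$. The relative interiors of the cones divide it into finitely many intervals. So there is one cone $C(p)\in M$ whose relative interior contains $p+\varepsilon v$ for all small $\varepsilon>0$. This cone contains $p$, and its linear span contains $v$.

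*Step 1. Let $\rho\neq\{0\}$ be a cone of $M$, and let $p$ lie in its relative interior. Then some vertex $z$ of $\rho$ satisfies $z+\varepsilon v\in C(p)$ for all small $\varepsilon>0$.*

The cone $\rho$ is a face of $C(p)$. If $v\in C(p)$, any vertex of $\rho$ will do.

Otherwise, no vertex of $C(p)$ is mapped to $0$ by $\pi$. So all its vertices are mapped to vertices of the simplicial cone $\pi(C(p))$. This cone has smaller dimension than $C(p)$, because $v$ lies in the span of $C(p)$. Hence two distinct vertices $z,z'$ of $C(p)$ are mapped to the same vertex. After rescaling them and possibly exchanging them,
$$z'=z+cv\qquad\text{with } c>0. \tag{1}$$

Take coordinates with respect to the vertices of $C(p)$, and let $p_z$ be the $z$-coordinate of $p$. The $z$-coordinate of $p+\varepsilon v$ is $p_z-\varepsilon/c$, and it is positive. So $p_z>0$, which means that $z$ is a vertex of $\rho$. For $0<\varepsilon<c$, the point $z+\varepsilon v$ lies in the relative interior of $\langle z,z'\rangle\subset C(p)$. This proves Step 1.

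*Step 2. Definition of $y^+$ and $s$.*

Let $y$ be far. Apply Step 1 with $\rho=\langle y\rangle$ and $p=y$. Since $v\notin C(y)$, equation (1) gives a vertex $y^+=y+cv$ with $c>0$. For small $\varepsilon>0$, the point $y+\varepsilon v$ lies in the relative interior of the edge $\langle y,y^+\rangle$ of $M$.

Take $\psi$ from Lemma 3. For every vertex $y$, far or not, define $s(y)$ by
$$\psi(y+\varepsilon v)=\psi(y)+\varepsilon s(y)\qquad\text{for small }\varepsilon>0 .$$
This is possible because $\psi$ is linear on $C(y)$. The value $s(y)$ does not depend on the scaling of $y$.

*Step 3. Proof of (a) and (b).*

The case $\rho=\{0\}$ is trivial. Otherwise let $p$ lie in the relative interior of $\rho$, and let $\lambda$ be a maximal cone of $S$ containing $C(p)$. Then $v\in\lambda$. By Lemma 3, choose a linear functional $\ell\le\psi$ on $\lambda$ with equality exactly on $C(p)$.

For each vertex $y$ of $\rho$ we have $\psi(y)=\ell(y)$ and $y+\varepsilon v\in\lambda$. Therefore $s(y)\ge\ell(v)$, with equality if and only if $y+\varepsilon v\in C(p)$ for small $\varepsilon>0$. By Step 1, equality holds for some vertex of $\rho$. Consequently,
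$$y\text{ minimizes } s \text{ among all vertices of }\rho\ \Longrightarrow\ y+\varepsilon v\in C(p)\text{ for small }\varepsilon>0. \tag{2}$$

Suppose that some minimizer $y$ is not far. Then either $y=v$, or $\langle y,v\rangle$ is an edge of $M$ whose relative interior meets $C(p)$, by (2). In both cases $C(p)$ contains $\rho$ and $v$. This proves (a).

It also shows that if $\rho$ has a far vertex, then all minimizers are far. So the vertex $y$ in (b) minimizes $s$ among all vertices of $\rho$. By (2), the relative interior of $\langle y,y^+\rangle$ meets $C(p)$. Hence $C(p)$ contains $\rho$ and $y^+$. ∎

For a vertex $w$ of a fan $A$, let $A-w$ be the subfan of cones not containing $w$.

**Lemma 5 (adding one vertex).** *Let $f:|A|\to|L|$ be compatible with $(A,L)$, let $w$ be a vertex of $A$, and put $v=f(w)$. Let $L\rightsquigarrow L'$. Assume that*

1. *$f:A-w\to L'$ is simplicial;*
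2. *if $v\ne0$, then $M=L'|_{\operatorname{St}_L(v)}$ is radial at $v$.*

*Then there is $A\rightsquigarrow A'$ such that $f:A'\to L'$ is simplicial. If $v\neq0$, each new vertex of $A'$ is mapped into $|M|$.*

*Proof.* If $v=0$, take $A'=A$ and use (F2). So let $v\ne0$.

Consider a cone $\langle w,\tau\rangle\in A$, where $\tau$ is the face opposite $w$. By compatibility, its image lies in a cone of $L$ containing $v$. Together with assumption 1, this gives
$$f(\tau)\in M. \tag{3}$$

Call a vertex $u$ of $A$ *active* if $\langle w,u\rangle$ is an edge and $f(u)$ is a far vertex of $M$. If there is no active vertex, then none of the cones (3) has a far vertex. In that case Lemma 4(a) and (F2) show that $f:A\to L'$ is simplicial.

Otherwise, choose an active vertex $u$ with $s(f(u))$ minimal, and put $y=f(u)$. The map $f$ takes $\langle u,w\rangle$ isomorphically onto $\langle y,v\rangle$. Subdivide the edge $\langle u,w\rangle$ at the point $x$ with $f(x)=y^+$.

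We check that assumption 1 still holds. Each new cone not containing $w$ is a face of a cone $\langle x,\tau\rangle$, where $\tau$ is as in (3) and $u\in\tau$. Every far vertex of $f(\tau)$ is the image of an active vertex. So $y$ minimizes $s$ among the far vertices of $f(\tau)$. By Lemma 4(b), $f(\tau)$ and $f(x)=y^+$ lie in a common cone of $M$. Now (F2) gives assumption 1. Compatibility and assumption 2 are unaffected, so the step can be repeated.

It remains to prove termination. For each active $u$, count the vertices of $M$ in the relative interior of $\langle f(u),v\rangle$, and add these counts. A step changes the set of neighbours of $w$ only by replacing $u$ with $x$. The relative interior of $\langle y^+,v\rangle$ is contained in that of $\langle y,v\rangle$ and omits the vertex $y^+$. So the sum strictly decreases, and the process stops. ∎

## 4. Proof of Theorem C′

We use induction on $d=\dim L$, with no restriction on $K$. If $d=0$, then $f=0$, which is simplicial. Let $d\ge1$, and assume the theorem for all targets of smaller dimension.

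**Claim.** *Let $0\ne v\in|L|$, let $S=\operatorname{St}_L(v)$, and let $L\rightsquigarrow L'$. There is $L'\rightsquigarrow L''$, with all subdivision points in $|S|$, such that $L''|_S$ is radial at $v$.*

Let $\pi$ be the quotient by $\mathbb Fv$. Every maximal cone $\lambda$ of $S$ contains $v$, so $\pi(\lambda)$ is a polyhedral cone of dimension at most $d-1$. By Lemma 1(c), $\pi(|S|)$ is the support of a fan $B$, and $\dim B\le d-1$.

Apply the induction hypothesis to $\pi$, with source $L'|_S$ and target $B$. We obtain $L'|_S\rightsquigarrow M$ and $B\rightsquigarrow B'$ such that $\pi:M\to B'$ is simplicial. Thus $M$ is radial at $v$. By (F1), the subdivisions leading to $M$ can be performed in $L'$. This proves the Claim.

By Lemma 1(b), we may assume that $f$ is compatible with $(K,L)$. Let $w_1,\dots,w_r$ be the vertices of $K$. Let $K_i$ be the subfan of cones whose vertices are all among $w_1,\dots,w_i$. So $K_0$ consists of the zero cone, and $K_r=K$.

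We construct
$$K=K^0\rightsquigarrow K^1\rightsquigarrow\dots\rightsquigarrow K^r,\qquad L=L^0\rightsquigarrow L^1\rightsquigarrow\dots\rightsquigarrow L^r$$
with the following properties.

- **(i)** All subdivision points of $K\rightsquigarrow K^i$ lie in $|K_i|$.
- **(ii)** The map $f:K^i|_{K_i}\to L^i$ is simplicial.

Both hold for $i=0$. Suppose they hold for $i-1$, and put $w=w_i$ and $v=f(w)$.

*First, make the target radial.* If $v=0$, put $L^i=L^{i-1}$. Otherwise let $S_i=\operatorname{St}_L(v)$, the star in the **original** fan $L$. The Claim gives $L^{i-1}\rightsquigarrow L^i$ such that $L^i|_{S_i}$ is radial at $v$.

*Second, lift these subdivisions to the part already treated.* Apply Lemma 2 to the simplicial map $f:K^{i-1}|_{K_{i-1}}\to L^{i-1}$. By (F1), this gives $K^{i-1}\rightsquigarrow\widetilde K$, with all subdivision points in $|K_{i-1}|$, such that $f:\widetilde K|_{K_{i-1}}\to L^i$ is simplicial.

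*Third, add the vertex $w$.* Put $A=\widetilde K|_{K_i}$. We claim that
$$A-w=\widetilde K|_{K_{i-1}}. \tag{4}$$

Indeed, $K_i-w=K_{i-1}$. By (i) and the second step, $A$ arises from $K_i$ by subdividing edges in $|K_{i-1}|$, and none of these edges contains $w$. Under such a subdivision, each new cone not containing $w$ lies in an old cone not containing $w$. So every cone of $A-w$ lies in $|K_{i-1}|$. The reverse inclusion holds because $w\notin|K_{i-1}|$. This proves (4).

By (4), the map $f:A-w\to L^i$ is simplicial. Also, $f$ is compatible with $(A,L)$. Lemma 5 therefore gives $A\rightsquigarrow A'$ such that $f:A'\to L^i$ is simplicial. Perform these subdivisions in $\widetilde K$, and call the result $K^i$. Then (i) and (ii) hold for $i$.

For $i=r$, statement (ii) is the theorem. ∎

## 5. Proofs of Theorems A, B and C

**Proof of Theorem C.** Replace each simplex $\sigma$ by the cone over $\sigma\times\{1\}$. Replace $f$ by the PL map $(tx,t)\mapsto(tf(x),t)$, for $t\ge0$. Apply Theorem C′, and intersect with the hyperplanes $t=1$. Edge subdivisions of the fans become edge subdivisions of the complexes. The map preserves $t$, so it restricts to a simplicial map of complexes. ∎

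**Proof of Theorem B.** Apply Theorem C to the given PL homeomorphism. A simplicial map that is bijective on the underlying polyhedra is an isomorphism of complexes. If the map is the identity, this says that $K'=L'$. ∎

**Proof of Theorem A.** List all simplices of $\alpha_1,\dots,\alpha_r$ as $T_1,\dots,T_m$. Let $K$ be the complex in $\mathbb R^{N+1}$ consisting of the pairwise disjoint simplices $T_j\times\{j\}$ and their faces. Let $L$ be any triangulation of $P$, and let $f:|K|\to|L|$ forget the last coordinate. Theorem C gives $K\rightsquigarrow K'$ and $L\rightsquigarrow M$ such that $f:K'\to M$ is simplicial.

An edge subdivision acts on the $n$-simplices by bisecting, one at a time, those that contain the edge. So the sequence $K\rightsquigarrow K'$ cuts each $T_j$ by bisections. Since $f$ is simplicial and is injective on $T_j\times\{j\}$, every resulting piece is an $n$-simplex of $M$. For each $i$, the pieces coming from $\alpha_i$ cover $P$. Hence they are exactly the $n$-simplices of $M$. ∎

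## 6. Locally finite complexes

In this section $\mathbb F=\mathbb R$, and complexes are countable and locally finite. A map is PL if its restriction to each simplex is a PL map into a finite subcomplex. It is *proper* if preimages of compact sets are compact.

A finite or infinite sequence of edge subdivisions of $K$ is *locally finite* if each simplex of $K$ contains only finitely many of the subdivision points. Such a sequence stabilizes on each simplex, so it defines a subdivision of $K$.

**Theorem D.** *Every proper PL map $f:|K|\to|L|$ becomes simplicial after locally finite sequences of edge subdivisions of $K$ and $L$. In particular, two locally finite triangulations that have a common subdivision have one obtained from each by a locally finite sequence of edge subdivisions.*

*Proof.* We first show that two successive locally finite sequences, with points $(p_i)$ and $(q_j)$, can be merged into one. Keep the order within each sequence. Insert $q_j$ after the finitely many $p_i$ that lie in a simplex of $K$ containing $q_j$. On each simplex of $K$, the points then occur in their original order. By (F1), the merged sequence consists of edge subdivisions and has the same result. It is locally finite.

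Enumerate the simplices of $K$. Apply Lemma 1(b) to the current subdivision of each in turn, extending the subdivisions by (F1). Each simplex meets only finitely many others, so this sequence is locally finite. By the merging argument, we may therefore assume that $f$ is compatible with $(K,L)$.

Enumerate the vertices $w_1,w_2,\dots$ of $K$, and run the construction of Section 4. Step $i$ takes place in finite subcomplexes and extends to the whole complexes by (F1). Put $S_i=\operatorname{St}_L(f(w_i))$. By the Claim and Lemmas 2 and 5, step $i$ subdivides the target only at points of $|S_i|$, and the source only at points of $f^{-1}(|S_i|)$.

Fix $\lambda\in L$. If $\lambda$ meets $|S_i|$, then $f(w_i)$ lies in the union of the simplices that meet $\lambda$. This union is compact, so by properness this happens for only finitely many $i$. Each simplex of $K$ is mapped into a simplex of $L$. Hence both sequences are locally finite.

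Finally, let $\sigma\in K$ and $f(\sigma)\subset\lambda\in L$. For large $i$ we have $\sigma\in K_i$, and the subdivisions of $\sigma$ and $\lambda$ have stabilized. By (ii), $f$ is simplicial in the limit. The last assertion of the theorem is the case of the identity map. ∎

## 7. Remarks

**Toric varieties.** Take $\mathbb F=\mathbb Q$ and $f=\mathrm{id}$ in Theorem C′. Any two rational simplicial fans with the same support then have a common refinement by star subdivisions at rational rays inside two-dimensional cones. Thus the weighted strong factorization of [AP] can be achieved with centres of codimension two only. We do not control the weights, so we make no claim about Oda's unimodular conjecture.

**Midpoints do not suffice.** Dissect a triangle in two ways, along two different medians. In any common refinement, the centroid is a vertex of some piece. Bisections at midpoints produce only vertices with dyadic barycentric coordinates. So Theorems A and B fail for geometric subdivisions restricted to midpoints.
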